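\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}\newcommand{\J}{\mathcal J}
\newcommand{\id}{\mathrm{id}}\newcommand{\const}{\mathrm{const}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{conj}{Conjecture}

\title{Reeb flows on $\R P^3$ and on convex hypersurfaces without elliptic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth, nondegenerate, linearly positive, tight contact form on $\R P^3$ which has exactly one contractible Reeb orbit of Conley--Zehnder index $2$ and no elliptic Reeb orbit. Thus the index hypothesis in Ferreira's existence theorem does not tolerate a single exception. The form comes from a Finsler metric on $S^2$, which disproves a conjecture of Long. We also obtain a smooth strictly convex hypersurface in $\R^4$ all of whose closed characteristics are hyperbolic. The main tool is a renormalization scheme for area-preserving maps of the disk.
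\end{abstract}

\section{Introduction}

Let $\lambda$ be a contact form on a closed three-manifold. By a \emph{Reeb orbit} we mean a closed, possibly multiply covered, trajectory of its Reeb flow. The orbit is \emph{elliptic} if the eigenvalues of its linearized return map lie on the unit circle, $\pm1$ included, and \emph{hyperbolic} otherwise. The form is \emph{nondegenerate} if $1$ never occurs as an eigenvalue. Smooth always means $C^\infty$.

A long-standing conjecture asserts that the Reeb flow on the boundary of a star-shaped domain in $\R^{2n}$ has an elliptic orbit. For convex domains this is known under a pinching condition \cite{Ek}, under central symmetry \cite{DDE}, and when there are finitely many simple orbits \cite{LZ}. The last result was recently strengthened by \c Cineli, Ginzburg and G\"urel \cite{CGG}, who point out that the conjecture is open even for nondegenerate convex hypersurfaces in $\R^4$. In this paper we show that the conjecture is false, and that so is its counterpart on $\R P^3$.

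\subsection{Elliptic Reeb orbits on $\R P^3$}

The tight contact structure on $\R P^3$ is a trivial bundle, and $CZ$ denotes the Conley--Zehnder index in a global trivialization. A tight contact form is \emph{linearly positive} if $CZ>0$ on all contractible orbits, and \emph{dynamically convex} if $CZ\ge3$ on them. Our starting point is the following result.

\begin{theorem}[Theorem 1.4 in \cite{Fe}]\label{ferreira}
A nondegenerate linearly positive tight contact form on $\R P^3$ with no contractible orbit of index $2$ has an elliptic orbit of index $1$.
\end{theorem}

For dynamically convex forms, degenerate or not, elliptic orbits were found by Abreu and Macarini \cite{AM} and by Hryniewicz and Salom\~ao \cite{HS}. See Shibata \cite{Sh} for other lens spaces.

\begin{rmk}
For the mere existence of an elliptic orbit, the other hypotheses of Theorem \ref{ferreira} are inessential. This follows from Macarini's argument in \cite[Remark 1.5]{Fe}: a tight form with no elliptic orbit is nondegenerate, equivariant symplectic homology gives it an orbit of index $1$, and the double cover of that hyperbolic orbit is contractible of index $2$.
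\end{rmk}

What remains is to decide whether the condition on orbits of index $2$ can be dropped, or relaxed to $CZ\ge2$. Our main result is that it cannot be relaxed even by one orbit.

\begin{theorem}\label{main}
There is a smooth tight contact form on $\R P^3$ all of whose Reeb orbits are hyperbolic, and all of whose contractible orbits have $CZ\ge3$, except for exactly one orbit, which has $CZ=2$. In particular, this form is nondegenerate and linearly positive.
\end{theorem}

\subsection{Closed geodesics on Finsler $2$-spheres}

The geodesic flow of a Finsler metric on $S^2$ is the Reeb flow of its Hilbert form, a tight contact form on $\R P^3$. Theorem \ref{ferreira} is therefore a partial result towards the following statement.

\begin{conj}[Conjecture 5 in \cite{Lo}]
Every Finsler metric on $S^2$ has an elliptic closed geodesic.
\end{conj}

The conclusion holds for a $C^2$-dense set of Riemannian metrics \cite{CO}. In the other direction, Gryuntal' \cite{Gr} found convex spheres whose \emph{simple} closed geodesics are hyperbolic. Donnay \cite{Do} found spheres whose closed geodesics are hyperbolic apart from finitely many degenerate ones. Neither example contradicts the conjecture.

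\begin{theorem}\label{finsler}
The form in Theorem \ref{main} can be taken to be a Hilbert form. Hence there is a smooth Finsler metric on $S^2$ all of whose closed geodesics are hyperbolic.
\end{theorem}

We make no claim about reversible or Riemannian metrics.

\subsection{Convex hypersurfaces and disk maps}

The construction on $S^3$, without the antipodal symmetry, can be kept convex.

\begin{theorem}\label{convex}
For every $\eta>0$ there is a smooth closed convex hypersurface in $\R^4$, $\eta$-close to the unit sphere in $C^1$ and with principal curvatures at least $\frac12-\eta$, all of whose closed characteristics are hyperbolic.
\end{theorem}

All three theorems rest on a two-dimensional one.

\begin{theorem}\label{disk}
There is a smooth area-preserving diffeomorphism of the closed disk all of whose periodic points are hyperbolic. Its boundary is standard in the sense of Section \ref{conv}.
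\end{theorem}

The topological model for Theorem \ref{disk} combines two known ideas. The first is to transfer an Anosov map of the torus to the sphere, as Katok did \cite{Ka}, and to blow up the singular points into holes. Here we follow Berger and Turaev \cite{BT}; see also \cite{Pr,Be}. The second is to nest periodic disks indefinitely, spreading each modification along a cycle of disks, as in the dissipative examples without sinks or sources \cite{BF,FY,GST}; compare \cite{FS}.

The difficulty is smoothness, since spreading along round disks controls only a few derivatives. Berger and Turaev use the fact that a small shear has a large effect on a thin disk. We factor an arbitrary map near the identity \emph{exactly} into pieces whose frequencies lie essentially in narrow sectors, and we place each piece in a thin disk adapted to its sector. This operation is a contraction in any prescribed $C^r$ norm, suitably weighted.

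Section \ref{review} collects standard material and Section \ref{secdisk} proves Theorem \ref{disk}. Section \ref{sechess} produces Hamiltonians with only hyperbolic orbits and a good lower bound on the Hessian. Section \ref{secgeom} deduces Theorems \ref{main}, \ref{finsler} and \ref{convex}.

\section{Quick review on area-preserving maps}\label{review}

\subsection{Conventions}\label{conv}

Write $\T=\R/\Z$ and $\sigma(\theta)=\sin2\pi\theta$. On $\C$ we use the action $I=\pi|z|^2$ and the angle $\theta=\arg z/2\pi$, so the area form is $dI\wedge d\theta$. Hamiltonians are $1$-periodic in time, and $\nabla$ refers to the space variables. Hamilton's equation is $\dot z=i\nabla H$, or $\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$ in any angle-action coordinates. A map or a Hamiltonian is \emph{of saddle type} if all its periodic orbits, including those on the boundary, are hyperbolic.

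A boundary circle of an area-preserving map has \emph{exponent} $\chi>0$ if, in angle-action coordinates in which the circle is $\{I=0\}$, the map is the time-one map of $\chi I\sigma(\theta)$ near it. The periodic points on such a circle are two hyperbolic fixed points. The circle is \emph{standard} if $\chi=1$. These notions are unchanged by $(\theta,I)\mapsto(-\theta,-I)$ and by rescaling the area form. So two maps can be glued smoothly along circles with the same exponent.

We use the following consequences of the theorems of Moser and Smale; see \cite{MS}. Here $D$ is the closed unit disk.
\begin{enumerate}[label=(M\arabic*)]
\item An orientation-preserving diffeomorphism between compact connected surfaces of equal area which preserves area near the boundary can be made area-preserving without changing it there. In particular, two lists of $\nu$ disjoint embeddings $D\to\operatorname{int}D$, all with the same constant positive Jacobian, differ by an area-preserving diffeomorphism supported in $\operatorname{int}D$.
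\item A compactly supported area-preserving diffeomorphism of the open disk is the time-one map of a compactly supported Hamiltonian, which may be taken to vanish for $|t|\le\frac14$. The same holds on the open annulus if the map has zero flux and is isotopic to the identity with compact support.
\end{enumerate}

\subsection{Blowing up the corners of a pillowcase}\label{pillow}

The sphere $\mathcal P=\T^2/\pm1$ has four \emph{corners}, the images of the fixed points of $-1$. Elsewhere the derivative of a map of $\mathcal P$ is a matrix, defined up to sign. Fix a closed double cone $\mathcal C\subset\R^2$ bounded by two lines. A map satisfies the \emph{cone condition} if its derivative sends $\mathcal C\setminus0$ into $\operatorname{int}\mathcal C$ at every point of its domain other than a corner. A matrix of determinant one with this property is hyperbolic. So if the map preserves area, its periodic orbits outside the corners are hyperbolic.

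Let $f$ be such an area-preserving map, defined on an open set containing the corners. Assume that it permutes the corners and is affine near them, with the same linear part along each cycle. In unimodular eigencoordinates $(x,y)$ this linear part is $\pm\exp(\chi_0X)$, where $\chi_0>0$ and $X$ is the Hamiltonian vector field of $\pi xy$. The next lemma is a mild version of Katok's slow-down.

\begin{lemma}\label{tune}
Given $\chi>0$, one can change $f$ in an arbitrarily small neighborhood of a corner, keeping the area and the cone condition, so that it equals $\pm\exp(\chi X)$ near that corner. The change is made by an isotopy preserving the half-axes.
\end{lemma}
\begin{proof}
The cone $\mathcal C$ contains the unstable axis in its interior and does not contain the stable axis. Hence $\exp(cX)$ satisfies the cone condition for every $c>0$. Use the time-one map of $c(\log\sqrt{x^2+y^2})\,\pi xy$, where the monotone function $c$ equals $\chi$ near $-\infty$, equals $\chi_0$ outside a tiny disk, and satisfies $|c'|+|c''|\le\eta$. The logarithm of the radius changes by a bounded amount in unit time. So the derivative of this map is everywhere $O(\eta)$-close to some $\exp(cX)$ with $c$ between $\chi$ and $\chi_0$. Take $\eta$ small. Interpolating linearly between $c$ and $\chi_0$ gives the isotopy.
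\end{proof}

Near a corner, $I=\frac\pi2(x^2+y^2)$ and $\theta=\frac1\pi\arg(x+iy)\in\T$ are angle-action coordinates on $\mathcal P$, and $\pi xy=I\sigma(\theta)$. \emph{Blowing up} the corner means replacing it by the circle $\{I=0\}$. The map extends smoothly, and a fixed corner becomes a boundary circle of exponent $\chi$.

\subsection{H\"older norms and potentials}

Let $\|\cdot\|_s$ be the $C^s$ norm on $\R^2$, with $\|u\|_{k+\alpha}=\max_{|\beta|\le k}\|\partial^\beta u\|_\alpha$ for $0<\alpha<1$. Let $\G$ be the group of smooth area-preserving diffeomorphisms of $\R^2$ equal to the identity outside $D$. Put $|g|_s=\|g-\id\|_s$ and $D'=\frac12D$. We use the usual interpolation and product inequalities, and
\begin{equation}\label{comp}
\|u\circ g^{-1}\|_s\le C_s(\|u\|_s+\|u\|_1|g|_s)\qquad(s\ge1,\ |g|_1\le\tfrac1{10});
\end{equation}
see \cite[Appendix A]{Ho}. The norm of a sum of functions with disjoint supports is at most twice the largest of their norms.

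We also use the Bogovski\u\i\ operator $\mathcal B$, from functions to vector fields, associated with a bump function supported in $D'$. It satisfies $\operatorname{div}\mathcal Bf=f$ when $\int f=0$. It preserves the property of being supported in $D$, and that of being supported in $D'$. It is a pseudodifferential operator of order $-1$ and type $(1,0)$ \cite{CM}. Such operators of order $m$ are locally bounded from $C^s$ to $C^{s-m}$ when $s$ and $s-m$ are positive nonintegers \cite[Chapter VI]{St}.

\begin{lemma}\label{chart}
Fix $0<\alpha<1$ and an integer $r\ge2$. To each smooth function $S$ supported in $D$ with $\|S\|_{2+\alpha}$ small one can associate $g_S\in\G$, with $g_0=\id$, so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\|g_S-\id-i\nabla S\|_{k+\alpha}\le C\|S\|_{2+\alpha}\|S\|_{k+1+\alpha}$ for $1\le k\le r$.
\item For every $k\ge1$, $|g_S|_{k+\alpha}$ is bounded in terms of $\|S\|_{k+1+\alpha}$.
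\item Every $g\in\G$ with $|g|_{1+\alpha}$ small is $g_S$ for a function $S$, its \emph{potential}, with $\|S\|_{k+1+\alpha}\le C_k|g|_{k+\alpha}$ for all $k\ge1$. If $g$ is supported in $D'$, so is $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\id+u$ preserves area if and only if $\operatorname{div}u+\det Du=0$. Also $\int\det Du=0$ when $u$ has compact support. So we set $g_S=\id+u$, where
\begin{equation}\label{fix}
u=i\nabla S-\mathcal B(\det Du).
\end{equation}
The right side is a contraction on a small ball of $C^{1+\alpha}$ fields supported in $D$. Its iterates $u_n$, starting from $0$, are smooth and satisfy $\|u_n\|_{1+\alpha}\le C\|S\|_{2+\alpha}$.

For $|\beta|=k-1\ge1$ the commutator $[\partial^\beta,\mathcal B]$ has order $k-3$. Leibniz's rule therefore gives
\[
\|\partial^\beta u_{n+1}\|_{1+\alpha}\le C\|S\|_{k+1+\alpha}+C\|u_n\|_{1+\alpha}\|u_n\|_{k+\alpha}+C_k\|u_n\|_{k-1+\alpha}^2,
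\]
with $C$ independent of $k$. By induction on $k$, a single smallness condition on $\|S\|_{2+\alpha}$ bounds $\sup_n\|u_n\|_{k+\alpha}$ in terms of $\|S\|_{k+1+\alpha}$, for every $k$. Hence $u$ is smooth and (b) holds. Part (a) follows from \eqref{fix} and
\[
\|\mathcal B(\det Du)\|_{k+\alpha}\le C_k\|u\|_1\|u\|_{k+\alpha}.
\]
For (c), write $g=\id+u$. The field $u+\mathcal B(\det Du)$ is divergence free and supported in $D$, or in $D'$. So it equals $i\nabla S$ with $S$ supported in the same disk. The last inequality bounds $S$, and $g=g_S$ by uniqueness in \eqref{fix}.
\end{proof}

\section{A disk map of saddle type via renormalization}\label{secdisk}

\subsection{Periodic holes}

Fix a compactly supported autonomous Hamiltonian on $\C$ equal to $(I-\pi)\sigma(\theta)$ near $\partial D$. Let $B^t$ be its flow and put $B=B^1$. An \emph{arrangement} is a list $A=(A_1,\dots,A_\nu)$ of affine maps with the same positive determinant, where $\nu\ge3$ is a power of $3$, such that the \emph{holes} $A_j(D)$ are disjoint and lie in $D'$.

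\begin{lemma}\label{model}
Every arrangement has a \emph{model}: an area-preserving diffeomorphism $P_A$ of $D$, equal to $B$ near $\partial D$, such that on $D$
\[
P_AA_j=A_{j+1}\quad(j<\nu),\qquad P_AA_\nu=A_1B,
\]
and whose periodic points outside the interiors of the holes are hyperbolic.
\end{lemma}
\begin{proof}
The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ satisfies the cone condition on $\mathcal P$, with $\mathcal C$ the union of the first and third quadrants. It fixes one corner and permutes the other three cyclically. Apply Lemma \ref{tune} with $\chi=1$ at the fixed corner and $\chi=\frac13$ at the others, and blow up all four. Fill the three permuted circles with equal rescaled copies of $D$, each mapped to the next by $B^{1/3}$.

After normalizing the total area and applying (M1), we have a map $P$ of $D$ equal to $B$ near $\partial D$. It has a cycle of three disks with return map $B$, and these occupy any prescribed proportion $\beta\in(0,1)$ of the area. Since $P=B$ near $\partial D$, we may replace this return map by $P$. Repeating this gives a cycle of $3^n$ disks with return map $B$, occupying the proportion $\beta^n$. Parametrize one disk by $D$ and the others by its forward images. Finally, use (M1) to move these parametrizations to the $A_j$.
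\end{proof}

For $g_1,\dots,g_\nu\in\G$, let $A[g_1,\dots,g_\nu]\in\G$ be equal to $A_jg_jA_j^{-1}$ on the $j$-th hole and to the identity elsewhere. Call $G\in\G$ \emph{renormalizable} for the model $P_A$ if $BG=P_A\,A[g_1,\dots,g_\nu]$ on $D$ for some $g_j\in\G$. In that case put
\[
\mathcal RG=g_\nu\cdots g_1.
\]
The return map of $BG$ to the first hole is conjugate by $A_1$ to $B\,\mathcal RG$. Renormalizability just says that $BG=P_A$ outside the holes. So it is a closed condition, and $\mathcal R$ is continuous in the $C^\infty$ topology.

Define $\Lambda_A(V)=B^{-1}P_A\,A[\id,\dots,\id,V]\in\G$. Then
\begin{equation}\label{ren}
\mathcal R\big(\Lambda_A(V)\,A[g_1,\dots,g_\nu]\big)=Vg_\nu\cdots g_1.
\end{equation}
Our goal is to find an infinitely renormalizable element of $\G$.

\subsection{Splitting a map among thin holes}

Fix an integer $r\ge2$ and put $\alpha=1/(10r)$. Let $e_j=e^{i\pi j/\nu}$ and $f_j=ie_j$. From now on $A$ denotes the \emph{thin arrangement}
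\[
A_j(z)=\frac{\langle z,e_j\rangle}4+i\Big(\frac{\langle z,f_j\rangle}{10\nu}+\frac j{4\nu}\Big),\qquad\det A_j=\frac1{40\nu}.
\]

\begin{prop}\label{split}
For every large $\nu$ there are $\delta,C>0$ and an operation
\[
g\mapsto\J g=A[g_1,\dots,g_\nu],\qquad g_\nu\cdots g_1=g,
\]
with the following properties. If $g\in\G$ is supported in $D'$ and $|g|_{1+\alpha}\le\delta$, then all the iterates $\J^mg$ are defined and
\[
|\J^mg|_s\le C\nu^{-m/2}|g|_s\qquad\text{for }s=1+\alpha\text{ and }s=r+\alpha.
\]
Moreover, for all $k,m\ge1$, the operation $\J^m$ sends $C^{k+\alpha}$-bounded sets of such maps to $C^{k+\alpha}$-bounded sets.
\end{prop}
\begin{proof}
In this proof, constants $C$ do not depend on $\nu$, while constants $C_\nu$ may.

\emph{Step 1: the linear estimate.} Take an even partition of unity $m_1,\dots,m_\nu$ on the unit circle, with $m_j$ supported within angle $\pi/\nu$ of $\pm e_j$ and with $l$-th derivative $O(\nu^l)$. Let $\Pi_j$ be the Fourier multiplier with symbol $m_j(\xi/|\xi|)$. We claim that for $S$ supported in $D$ and $a+b\le r+1$,
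\begin{equation}\label{sector}
\|\partial_{e_j}^a(\nu\partial_{f_j})^b\Pi_jS\|_\alpha\le C\|S\|_{a+b+\alpha}.
\end{equation}
On $\{|\xi|\le2\}$ the symbol of this operator is bounded uniformly in $\nu$, and $|\hat S|\le C\|S\|_0$. This handles the low frequencies. Next cut the symbol off smoothly to $|\xi|\sim2^l$ and divide it by $2^{l(a+b)}$. In the variables $2^{-l}(\langle\xi,e_j\rangle,\nu\langle\xi,f_j\rangle)$, the result lies in a fixed bounded subset of $C_c^\infty$. The $L^1$ norm of the convolution kernel is invariant under linear changes of the frequency variable, so it is at most $C$. The Littlewood--Paley description of H\"older spaces \cite[Chapter VI]{St} now gives \eqref{sector}.

Fix a cutoff $\psi$ supported in $D$ and equal to $1$ on $D'$. For $S$ supported in $D'$ put
\[
S_j=\psi\,\Pi_jS,\qquad\tilde S_j=\frac1{40\nu}\,S_j\circ A_j^{-1}.
\]
Then $\sum S_j=S$. Under $A_j$, the derivatives $\partial_x$ and $\partial_y$ correspond to $4\partial_{e_j}$ and $10\nu\partial_{f_j}$. Composition with $A_j^{-1}$ multiplies the $C^\alpha$ norm by at most $C\nu^\alpha$. So \eqref{sector} yields
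\begin{equation}\label{linear}
\|\tilde S_j\|_{k+\alpha}\le C\nu^{\alpha-1}\|S\|_{k+\alpha}+C_\nu\|S\|_{k-1+\alpha}\qquad(0\le k\le r+1).
\end{equation}
The last term comes from derivatives falling on $\psi$, and is absent for $k=0$.

\emph{Step 2: the factorization.} Let $S$ be the potential of $g$, and assume that $\eta=\|S\|_{2+\alpha}$ is small depending on $\nu$. Define
\[
\Phi_j=g_{S_1+\dots+S_j},\qquad g_j=\Phi_j\Phi_{j-1}^{-1},\qquad\J g=A[g_1,\dots,g_\nu].
\]
Since $\Phi_0=\id$ and $\Phi_\nu=g$, we have $g_\nu\cdots g_1=g$. The map $\J g$ is supported in $D'$. The operation $\J$ preserves boundedness in every $C^{k+\alpha}$, by Lemma \ref{chart}(b),(c) and because the proof of \eqref{sector} works for derivatives of any order.

Put $w_j=DA_j\,(\Phi_j-\Phi_{j-1})\circ A_j^{-1}$ and $\tilde\Phi_j=A_j\Phi_{j-1}A_j^{-1}$. Then
\[
\J g-\id=\sum_jw_j\circ\tilde\Phi_j^{-1},
\]
and the summands have disjoint supports. As $DA_j(i\nabla S_j)\circ A_j^{-1}=i\nabla\tilde S_j$, Lemma \ref{chart}(a) gives, for $s\in\{1+\alpha,r+\alpha\}$,
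\[
\|w_j-i\nabla\tilde S_j\|_s\le C_\nu\eta\|S\|_{s+1},\qquad\|w_j\|_s+|\tilde\Phi_j|_s\le C_\nu\|S\|_{s+1}.
\]
Let $S'$ be the potential of $\J g$. From \eqref{comp}, \eqref{linear} and Lemma \ref{chart}(c) we obtain, for $k\in\{2,r+1\}$,
\begin{equation}\label{strong}
\|S'\|_{k+\alpha}\le(C\nu^{\alpha-1}+C_\nu\eta)\|S\|_{k+\alpha}+C_\nu\|S\|_{k-1+\alpha}.
\end{equation}
Furthermore, the fields $i\nabla S'$, $\J g-\id$, $\sum w_j$ and $\sum i\nabla\tilde S_j$ differ by at most $C_\nu\eta^2$ in $C^0$. Integrating, and using \eqref{linear} with $k=0$, we get
\begin{equation}\label{weak}
\|S'\|_\alpha\le C\nu^{\alpha-1}\|S\|_\alpha+C_\nu\eta^2.
\end{equation}

\emph{Step 3: contraction.} Put $\vartheta=\nu^{-1/2}$ and take $\nu$ so large that $C\nu^{\alpha-1}\le\vartheta/4$. By interpolation there is $\Gamma=\Gamma(\nu)$ such that the last term of \eqref{strong} is at most $\frac\vartheta4\|S\|_{k+\alpha}+\frac\vartheta2\Gamma\|S\|_\alpha$. For small $\eta$, \eqref{strong} and \eqref{weak} then give
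\[
\|S'\|_{k+\alpha}+\Gamma\|S'\|_\alpha\le\vartheta\big(\|S\|_{k+\alpha}+\Gamma\|S\|_\alpha\big),\qquad k\in\{2,r+1\}.
\]
The case $k=2$ shows that smallness persists, so $\J$ can be iterated. By Lemma \ref{chart}, the expression in parentheses is comparable to $|g|_{k-1+\alpha}$.
\end{proof}

\subsection{Words and round holes}

The operation $\J$ applies only near the identity, whereas the models are far from it. We therefore keep large maps factored into small ones. A \emph{word} is a finite sequence $w=(g_1,\dots,g_n)$ of elements of $\G$, its \emph{letters}, with $|g_l|_1\le\frac1{10}$. Put $\bar w=g_n\cdots g_1$ and $|w|_s=\max_l|g_l|_s$. Let $Y(s,M)$ be the set of words of length at most $M$ with $|w|_s\le M$.

\begin{prop}\label{words}
For every integer $r\ge2$ there is $M_r$ such that, for every $M$, there is a map $T\colon Y(r+1,M)\to Y(r,M_r)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
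\item There is a nonempty finite sequence of models, independent of $w$, for which $\overline{Tw}$ can be renormalized successively, with final result $\bar w$.
\item For every integer $s\ge1$, $T$ sends $C^{s+1}$-bounded sets to $C^s$-bounded sets.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $\nu\ge40$ as in Proposition \ref{split}, and so large that $D'$ contains $\nu$ disjoint disks of radius $(40\nu)^{-1/2}$. Constants may now depend on $r$ and $\nu$. Let $R$ be an arrangement of homotheties of this ratio, which is at least $1/\nu$. By (M1) there is $\Psi\in\G$, supported in $\operatorname{int}D$, with $\Psi R_j=A_j$ on $D$. Choose a model $P_R$ and take $P_A=\Psi P_R\Psi^{-1}$.

Let $w$ be a list of at most $\nu^k$ elements of $\G$, padded with identities. Let $R^k[w]$ be the map obtained by placing these elements in the disks $R_{j_1}\cdots R_{j_k}(D)$, in the order in which $j_1$ varies fastest, then $j_2$, and so on. Scaling gives
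\begin{equation}\label{round}
|R^k[w]|_s\le2\nu^{k(s-1)}|w|_s\qquad(s\ge1).
\end{equation}
Put $m=4rk$ and $W_k=\Lambda_A^m\Lambda_R^k(\id)$. Applying \eqref{ren} $m$ times for $P_A$ and then $k$ times for $P_R$, we find
\begin{equation}\label{unfold}
\mathcal R^{m+k}\big(W_k\circ\J^mR^k[w]\big)=\mathcal R^k\big(\Lambda_R^k(\id)\circ R^k[w]\big)=\bar w
\end{equation}
whenever $|R^k[w]|_{1+\alpha}\le\delta$.

\medskip\noindent\textbf{Claim.} For large $k$ there is a word $v_k$ of length less than $\nu^{k-1}$ with $\bar v_k=W_k$ and $|v_k|_{1+\alpha}\le\nu^{-k/4}$.

\begin{proof}[Proof of the Claim]
The point is to express $W_k$ through round holes only. Let $\Psi_0=\id$ and $\Psi_n=\Psi\,R[\Psi_{n-1},\dots,\Psi_{n-1}]$. Conjugation by $R[F,\dots,F]$ turns $B\Lambda_R(V)$ into $B\Lambda_R(V')$, where $BV'=FBVF^{-1}$. Conjugation by $\Psi$ turns $B\Lambda_R(V')$ into $B\Lambda_A(V')$. By induction, $B\Lambda_A^n(V)=\Psi_nB\Lambda_R^n(V)\Psi_n^{-1}$. Hence
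\[
W_k=(B^{-1}\Psi_mB)\,\Lambda_R^{m+k}(\id)\,\Psi_m^{-1}.
\]
Here $\Psi_m$ is the product of the maps $R^l[\Psi,\dots,\Psi]$ for $0\le l<m$. Similarly, $\Lambda_R^{m+k}(\id)$ is the product of the maps $R^l[\id,\dots,\id,B^{-1}P_R]$ for $0\le l<m+k$.

By (M2), each of $\Psi^{\pm1}$ and $B^{-1}P_R$ is a product of $n$ elements $g\in\G$ with $|g|_{1+\alpha}\le C/n$, for any $n$. Conjugation by the fixed smooth map $B$ multiplies $|g|_{1+\alpha}$ by at most $C$ when $|g|_{1+\alpha}\le1$. By \eqref{round}, $W_k$ is thus a product of $(3m+k)n$ elements with
\[
|g|_{1+\alpha}\le C\nu^{(m+k)\alpha}/n\le C\nu^{k/2}/n.
\]
Take $n=\lceil C\nu^{3k/4}\rceil$. The length is then $O(k\nu^{3k/4})$.
\end{proof}

Let $\mathcal W_k$ be the set of words of length at most $\nu^k$ with $|w|_{1+\alpha}\le\nu^{-k/4}$. For $w\in\mathcal W_k$ and large $k$, \eqref{round} gives $|R^k[w]|_{1+\alpha}\le2\nu^{k(\alpha-1/4)}\le\delta$. Let $T_kw$ consist of the letter $\J^mR^k[w]$ followed by $v_k$. For large $k$ and $s\in\{1+\alpha,r+\alpha\}$,
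\[
|\J^mR^k[w]|_s\le2C\nu^{-2rk}\nu^{rk}|w|_s\le\tfrac12|w|_s.
\]
So there is $k_0$, depending only on $r$, such that for all $k\ge k_0$
\begin{equation}\label{contract}
T_k(\mathcal W_k)\subset\mathcal W_k\cap\mathcal W_{k-1},\qquad|T_kw|_{r+\alpha}\le\max\{|v_k|_{r+\alpha},\tfrac12|w|_{r+\alpha}\}.
\end{equation}
Set $M_r=\max\{\nu^{k_0},|v_{k_0}|_{r+\alpha}\}$.

Now let $M$ be given. A letter $g$ of a word in $Y(r+1,M)$ has a classical generating function supported in $D$. Multiplying it by $\tau\in[0,1]$ gives a path $g^\tau$ in $\G$ from $\id$ to $g$. This path is bounded in $C^s$ in terms of $|g|_s$, and is Lipschitz in $C^2$ with a constant depending only on $|g|_3\le M$. Replace $g$ by the $n=\lfloor\nu^k/M\rfloor$ letters $g^{l/n}(g^{(l-1)/n})^{-1}$, which have size $O(1/n)$ in $C^2$. For some $k\ge k_0$ depending on $M$, this sends $Y(r+1,M)$ into $\mathcal W_k$ without changing products.

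Next apply $T_k,T_{k-1},\dots,T_{k_0}$. The image is a subset of $\mathcal W_{k_0}$ bounded in $C^{r+\alpha}$. By \eqref{contract}, a fixed number of further applications of $T_{k_0}$ sends it into $Y(r,M_r)$. This defines $T$. Property (i) follows from \eqref{unfold}. Property (ii) holds because every $T_k$ preserves boundedness in $C^{s+\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disk}]
Proposition \ref{words} provides maps $T^{(n)}\colon Y(2n+2,M_{2n+2})\to Y(2n,M_{2n})$ for $n\ge1$. Let $G_n$ be the product of the word $T^{(1)}\cdots T^{(n)}(\id)$, which has length at most $M_2$. For $n\ge l$, the words $T^{(l)}\cdots T^{(n)}(\id)$ are bounded in $C^{2l}$. By (ii), the sequence $G_n$ is bounded in $C^{l+1}$. As $l$ is arbitrary, a subsequence converges in $C^\infty$ to some $G\in\G$.

Concatenate the sequences of models of $T^{(1)},T^{(2)},\dots$. By (i), $G_n$ can be renormalized along at least the first $n$ of these models. Since this is a closed condition, $G$ can be renormalized along all of them.

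Let $P$ be the first model. Outside the interiors of its holes, $BG$ and $P$ agree together with their derivatives. A nonhyperbolic periodic orbit of $BG|_D$ therefore lies in the holes. It gives a nonhyperbolic periodic orbit of $B\,\mathcal RG|_D$ with at most a third of the period. This could be repeated forever, which is absurd. So $BG|_D$ is of saddle type. It equals $B$ near $\partial D$.
\end{proof}

From now on, \emph{capping} a standard boundary circle means gluing in a copy of this disk map, of any area we like.

\section{Hessian bounds via resonances}\label{sechess}

Theorem \ref{disk} gives no control on the Hessian of a generating Hamiltonian. We regain control by placing disks of saddle type in periodic islands, where the same dynamics is run more slowly. The regions between the islands must be filled with Hamiltonians of saddle type that are $C^2$-close to rotations.

\subsection{Slow Hamiltonians on the cylinder}

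We use angle-action coordinates $(\varphi,E)$ on annuli, and $\tau$ for time. Suppose both boundary circles of an annulus map have exponents. Lift the map to the universal cover so that the fixed points on the lower circle stay fixed. Those on the upper circle are then translated by an integer $d$, the \emph{twist} of the map.

\begin{lemma}\label{generate}
An area-preserving diffeomorphism $G$ of $\T\times[E_0,E_1]$ with boundary exponents $\chi_0,\chi_1$ and twist $d$ is the time-one map of a Hamiltonian $K$ which equals
\[
(E-E_0)\chi_0\sigma(\varphi)\ \text{ near }E_0,\qquad c+(E-E_1)\big(d+\chi_1\sigma(\varphi-d\tau)\big)\ \text{ near }E_1,
\]
for a constant $c$. For $|\tau|\le\frac14$ we may take $K=0$ outside any given neighborhood of the boundary.
\end{lemma}
\begin{proof}
Cut off these two expressions near the boundary, and let $G_0$ be the time-one map of the result. Then $G_0^{-1}G$ has compact support. It is isotopic to the identity with compact support, because the twists agree. Its flux is an affine function of $c$ with slope $\pm1$. Choose $c$ so that the flux vanishes, apply (M2), and compose the two flows.
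\end{proof}

Put $a_b=\sigma/(1-b\sigma)$ for small $b\ge0$, so that $a_0=\sigma$.

\begin{lemma}\label{annulus}
There is $b_0>0$ and a $C^2$-bounded family of Hamiltonians $K^a$ of saddle type on $\T\times[0,1]$, for $a\in\{\sigma/2\}\cup\{a_b:0\le b\le b_0\}$, such that $K^a=E\sigma(\varphi)$ near $E=0$ and $K^a=\const+(E-1)(1+a(\varphi-\tau))$ near $E=1$.
\end{lemma}
\begin{proof}
On $\mathcal P$, with coordinates $(\varphi,e)$, let $U(\varphi,e)=(\varphi+2e,e)$ and $V(\varphi,e)=(\varphi,e+2\varphi)$. The map $VU$ fixes the corners. Its matrix is positive, so it satisfies the cone condition for the first and third quadrants. Apply Lemma \ref{tune}, blow up the corners, and cap the two with $\varphi=\frac12$. We get an annulus map of saddle type with any prescribed boundary exponents.

Its twist is $\pm1$. Indeed, the directions of $\mathcal C$ form an arc on each boundary circle, and both $U$ and $V$ send these arcs into themselves. The path $\{0\}\times[0,\frac12]$ joins the two arcs and is fixed by $V$. Its image $\{(2e,e)\}$ under $U$ winds once around the annulus. The isotopy of Lemma \ref{tune} does not change the twist. The conjugation $(\varphi,E)\mapsto(\varphi,1-E)$ changes its sign, so we may assume $d=1$. Lemma \ref{generate} gives $K^\sigma$ and $K^{\sigma/2}$.

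To obtain $K^{a_b}$, add $\psi(E)(E-1)(a_b-\sigma)(\varphi-\tau)$ to $K^\sigma$. Here $\psi$ is a fixed cutoff, equal to $1$ near $E=1$ and supported very close to it. Pass to the angle $\varphi-\tau$, and then to the flat coordinates at the corner. The added term becomes a cutoff of a homogeneous function of degree $2$, with Hessian $O(b)$ away from the corner. So the cone condition persists for small $b$. The orbits on the boundary remain hyperbolic because $a_b$ has simple zeros.
\end{proof}

We now exchange the roles of time and angle. Given a Hamiltonian $K$ on an annulus and a large integer $N$, define a Hamiltonian $h(t,x,y)$, with angle $x\in\T$ and action $y$, by
\begin{equation}\label{invert}
h=\frac E{N^2},\qquad\text{where}\quad Ny=E+\frac1NK(x,t-Nx,E).
\end{equation}
By the implicit function theorem, $h=y/N-N^{-3}\tilde K(x,t-Nx,Ny)$ with $\tilde K$ bounded in $C^2$. Thus for $N\ge N_0$,
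\begin{equation}\label{slow}
0<\partial_yh\le2/N,\qquad|\partial_t^k\nabla^l(h-y/N)|\le CN^{l-3}\quad(k+l\le2),
\end{equation}
where $N_0$ and $C$ depend only on $\|K\|_2$.

Use $x$ as the parameter along a trajectory of $h$, and put $\varphi=t-Nx$. Differentiating \eqref{invert} gives $d\varphi/dx=\partial_EK$ and $dE/dx=-\partial_\varphi K$. So $h$ is of saddle type if $K$ is.

Say that $h$ has an \emph{end of type $(N,a)$} at $y=y_0$ if, near that circle,
\[
h=\const+\frac{y-y_0}{N+a(t-Nx)}.
\]
A boundary expression $c+(E-E_1)(d+a(\varphi-d\tau))$ of $K$ produces an end of type $(N+d,a)$. Hence $K^a$ gives a Hamiltonian of saddle type on a cylinder of height between $1/(2N)$ and $2/N$, with ends of types $(N,\sigma)$ and $(N+1,a)$. We call it a \emph{block}. For blocks, the constants $C$ and $N_0\ge4$ are absolute. The reflection $-h(t,x,-y)$ exchanges the two ends. Blocks can be stacked along ends of equal type, after translating $y$ and adding constants.

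We also need a cylinder containing a saddle. As in the flow of Bonatti and Langevin \cite{BL}, its hyperbolicity comes from the strong shear near the saddle. Let $o=(0,0)\in\T\times\R$, and let $\varrho$ be the distance to $o$.

\begin{lemma}\label{saddle}
Let $\eta>0$, $N_1>0$ and $a\in\{\sigma,\sigma/2\}$. There are $y_\pm$ with $1-\eta<\pm y_\pm\le1$ and a Hamiltonian $h$ of saddle type on $(\T\times[y_-,y_+])\setminus\{o\}$ such that:
\begin{enumerate}[label=(\roman*)]
\item the lower and upper ends have types $(N_-,\sigma)$ and $(N_+,a)$, with $N_\pm\ge N_1$;
\item near $o$, $h$ is a positive constant times $y\varrho$;
\item $0<\partial_yh\le\eta$ and $|\nabla^2h|+|\nabla h|/\varrho\le\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The passage near $o$.} Fix a smooth nondecreasing function $g$ with $g(u)=u$ near $0$ and $g(u)=1$ for $u\ge1$. For large $\ell$ and $N>4\ell$ put
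\[
h_0=\frac yN\,g\Big(\frac{N\varrho}\ell\Big).
\]
Away from $o$ we have $0<\partial_yh_0\le C/N$ and $|\nabla^2h_0|+|\nabla h_0|/\varrho\le C/\ell$. Write $x+iy=\varrho e^{i\vartheta}$. The formula
\begin{equation}\label{branch}
\xi_1+i\xi_2=\sqrt2\,\varrho\,e^{i\vartheta/2}
\end{equation}
gives area-preserving coordinates on the double cover branched at $o$. In them, $h_0=\xi_1\xi_2/\ell$ near $o$.

On the level $h_0=E/N^2\ne0$, the passage from $x=-\frac14$ to $x=\frac14$ takes a time $N/2+T(E)$. By scaling, $T$ does not depend on $N$. It vanishes for $|E|\ge\ell$. The linear form of the saddle shows that $T'(E)=-\ell/E+O(1)$ as $E\to0$. Put $Z(\varphi,E)=(\varphi+T(E),E)$ for $E\neq0$.

\emph{A return map of saddle type.} Choose a function $\hat T$ on $[0,\frac12]\setminus\{\frac14\}$ with $|\hat T'|\ge10$. We require that it equal $T(e-\frac14)$ near $\frac14$, be affine near $0$ and $\frac12$, and take integer values at these two points. The shear $\hat Z(\varphi,e)=(\varphi+\hat T(e),e)$ is then a smooth map of $\mathcal P$ minus the circle $\gamma=\{e=\frac14\}$, and it fixes the corners.

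With $V$ as in Lemma \ref{annulus}, the map $V\hat Z$ satisfies the cone condition for $\mathcal C=\{|\delta\varphi|\le|\delta e|\}$. Indeed, the image of a nonzero vector of $\mathcal C$ satisfies $|\delta\varphi'|\ge9|\delta e|$ and $|\delta e'|\ge2|\delta\varphi'|-|\delta e|>|\delta\varphi'|$. Blow up the corners to standard circles, and cap the two with $\varphi=\frac12$ so that each side of $\gamma$ has area $\ell+2$. Call the resulting map $f$. It is of saddle type.

By (M1), identify the surface with $\T\times[-\ell-2,\ell+2]$, respecting the boundary coordinates and the coordinates $(\varphi,E)=(\varphi,e-\frac14)$ near $\gamma$. The map $G=fZ^{-1}$ equals $V$ near $\gamma$. So it extends to an area-preserving diffeomorphism of the annulus, with standard boundary and some twist $d$.

\emph{Assembly.} Generate $G$ by a Hamiltonian $K$ as in Lemma \ref{generate}, vanishing where $|\tau|\le\frac14$ and $|E|\le\ell+1$. Define $h$ by \eqref{invert}. On $\{|x|\le\frac14,\ |Ny|\le\ell+1\}$ we have $h=y/N$, and there we replace $h$ by $h_0$.

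The angle $x$ increases along every trajectory, so every periodic orbit crosses $\{x=\frac14\}$. The return map to this section is conjugate to $GZ=f$. Hence $h$ is of saddle type. Its ends have types $(N,\sigma)$ and $(N+d,\sigma)$.

On each end, stack alternately a block and its reflection until the boundary is within $O(1/N)$ of $y=\pm1$. Finish the upper stack with a block made from $K^a$. By \eqref{slow}, (i)--(iii) hold if we take first $\ell$ and then $N$ large.
\end{proof}

\subsection{Annuli and resonances in the plane}

Let $p/q$ be a reduced fraction, $L$ a multiple of $q$, and $j=L/q$. Let $\Omega\subset\C$ and $\Theta\colon\Omega\to\T\times\R$ be invariant under rotation by $2\pi/q$. Assume $dI\wedge d\theta=\mu\,\Theta^*(dy\wedge dx)$ for a constant $\mu\ne0$. We \emph{transplant} a Hamiltonian $h$ to the plane by
\begin{equation}\label{transplant}
H(t,z)=\frac pqI+j\mu\,h\big(jt,\Theta(\zeta)\big),\qquad\zeta=e^{-2\pi ipt/q}z.
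\end{equation}
This is $1$-periodic in $t$. Its closed orbits project to closed orbits of $h$, so they are hyperbolic if $h$ is of saddle type and $\Theta$ is a local diffeomorphism.

For a sign $s$, say that the circle $\{I=I_0\}$ has \emph{type $(p/q,s,N,a)$} if, near it,
\begin{equation}\label{type}
\begin{gathered}
H=\const+(I-I_0)\Big(\frac pq+\frac{sL}{q^2(N+a(\varphi))}\Big),\\
\varphi=\frac{Lt}q-sN(q\theta-pt)+\const.
\end{gathered}
\end{equation}
If $x=sq\arg\zeta/2\pi+\const$ and $y$ is affine in $I$, an end of type $(N,a)$ is transplanted to a circle of this type. The rescaling $c^2H(t,z/c)$ preserves types and Hessian bounds, and a rotation adjusts the constant in $\varphi$. So pieces can be glued along circles of equal type.

Transplant a block with $\Theta=(sq\theta,\pm q(I-I_0)/I_0)$, so that $|\mu|=I_0/q^2$. We get a round annulus with boundary types $(p/q,s,N,\sigma)$ and $(p/q,s,N+1,a)$, in either radial order. On it $|I-I_0|\le I_0/2$, and so $|D\Theta|^2+|D^2\Theta|\le Cq^2/I_0$. By \eqref{slow},
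\begin{equation}\label{cost}
\big|\nabla^2H-2\pi\tfrac pq\big|\le\frac{C_1L}{qN}
\end{equation}
for an absolute constant $C_1\ge1$.

Now fix $0<\eps<\frac1{10}$, an integer $Q\ge C_1/\eps$, and a multiple $L$ of $Q!$ with $L>N_0$ and $1/L\le b_0$. We use only fractions with $q\le Q$. Recall that consecutive such fractions $p/q<p'/q'$ satisfy $p'q-pq'=1$ and $q+q'>Q$.

An \emph{admissible circle of type $(p/q,s)$} is one of type $(p/q,s,N,\sigma)$ with $N\ge LQ/q$. For blocks with such $N$, the right side of \eqref{cost} is at most $\eps$. Along their trajectories
\begin{equation}\label{long}
0<dx/dt<\tfrac12,
\end{equation}
so they contain no orbit of period $1$ or $2$.

\begin{lemma}\label{join}
Two admissible circles can be joined, in either radial order, by a round annulus with a Hamiltonian of saddle type satisfying $\nabla^2H\ge2\pi(p/q-\eps)$, in each of the following cases:
\begin{enumerate}[label=(\roman*)]
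\item both have type $(p/q,s)$;
\item they have types $(p/q,+)$ and $(p'/q',-)$, with $p/q<p'/q'$ consecutive.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), stack blocks. For (ii), put $n=q+q'$. We claim that the types
\[
(p/q,+,Ln/q,a_{1/L})\qquad\text{and}\qquad(p'/q',-,Ln/q',\sigma)
\]
coincide. Using $p'q-pq'=1$, their phases are $\varphi=L((p+p')t-n\theta)$ and $-\varphi$. Substituting into \eqref{type}, the coefficient of $I-I_0$ is in both cases
\[
\frac{p+p'}n-\frac{\sigma(\varphi)}{n\,(Ln-q'\sigma(\varphi))}.
\]
The second type is admissible. One block joins the first type to $(p/q,+,Ln/q-1,\sigma)$, which is admissible since $n\ge Q+1$. Now apply (i) on both sides.
\end{proof}

For $\kappa\ge\eps$, an \emph{$(s,\kappa)$-disk} is a Hamiltonian of saddle type on a round disk, with admissible boundary of type $(0/1,s)$ and with $\nabla^2H\ge-2\pi\kappa$. By Lemma \ref{join}(i), we may give its boundary any $N\ge LQ$.

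\begin{lemma}\label{resonance}
Suppose that an $(s,\kappa)$-disk exists, and let $2\le q\le Q$. There are Hamiltonians of saddle type with
\[
\nabla^2H\ge2\pi\big(p/q-\max\{\eps,\kappa/q\}\big)
\]
on each of the following domains:
\begin{enumerate}[label=(\alph*)]
\item a round annulus, with admissible outer boundary of type $(p/q,s)$ and admissible inner boundary of type $(p/q,-s)$;
\item if $q=2$, a round disk with admissible boundary of type $(p/q,s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega$ be a round annulus in case (a), or a round disk in case (b), minus $q$ round \emph{islands} permuted cyclically by the rotation through $2\pi/q$. Let $X$ be the double cover of $\T\times[-1,1]$ which is branched at $o$ and connected over the upper boundary. It is a pair of pants, with the smooth structure and area form given by \eqref{branch}.

In case (a), identify $\Omega/\Z_q$ with $X$ so that the island corresponds to the upper boundary. In case (b), identify $\Omega$ with $X$ so that $-1$ is the deck transformation and the outer circle corresponds to the upper boundary. By (M1) we may assume that the identification multiplies the area form by a constant. In case (b) we apply (M1) in the quotient by $-1$, after making the identification linear near the origin. We may also assume that, in polar coordinates about the center of each boundary circle, $x$ is affine in $\theta$ and $y$ is affine in $I$ near that circle.

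This gives $\Theta\colon\Omega\to\T\times[-1,1]$. The direction of increasing $x$ agrees with the boundary orientation over one end of the cylinder, and disagrees over the other. So, after reflecting $\Omega$ if necessary, $dx/d\theta$ takes the following values:
\[
\begin{array}{c|ccc}
&\text{outer circle}&\text{inner circle}&\text{islands}\\\hline
\text{(a)}&sq&-sq&2s\\
\text{(b)}&2s&&s
\end{array}
\]

Transplant the Hamiltonian of Lemma \ref{saddle}, with $a=\sigma/2$ in case (a) and $a=\sigma$ in case (b). Take $N_1=LQ$ and $\eta$ small, so that the boundary circles are only moved slightly, to concentric ones. The result is smooth at the branch points. These are hyperbolic periodic points, since $y\varrho=\xi_1\xi_2$.

The branching map is homogeneous of degree one, so $|D\Theta|\le C$ and $|D^2\Theta|\le C/\varrho$. Since $\Theta$ and $j$ do not depend on $\eta$, for small $\eta$ we have $|\nabla^2H-2\pi p/q|\le\eps$. Also \eqref{long} holds away from the branch points. The outer and inner circles have the required types.

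It remains to fill the islands. In polar coordinates about the center $\zeta_0$ of one of them, the second term of \eqref{transplant} is
\[
\const+\frac{sj(I-I_0)}{N'+\sigma(jt-sN'\theta+\const)},
\]
where $N'=2N_+$ in case (a) and $N'=N_-$ in case (b). This is the boundary expression of $\frac1qH'(t/q,\zeta-\zeta_0)$, where $H'$ is an $(s,\kappa)$-disk with boundary parameter $N'$, suitably rescaled and rotated. Extend the second term over this island by that function. Extend it over the other islands by requiring $H$ to be $1$-periodic.

The return map of the cycle of islands is conjugate to the time-one map of $H'$. On the islands, $\nabla^2H\ge2\pi(p-\kappa)/q$.
\end{proof}

\subsection{Improving the Hessian bound}

\begin{lemma}\label{start}
A $(+,\kappa)$-disk exists for some $\kappa$.
\end{lemma}
\begin{proof}
Identify $\mathcal P$ with the Riemann sphere so that $\infty,1,-1$ are corners. The Chebyshev polynomial of degree $L$ is a branched cover of $\mathcal P$ by a sphere. It has one point of local degree $L$ over $\infty$, local degrees $1$ or $2$ over the other corners, and no further branching.

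The fundamental group of $\mathcal P$ minus the corners has finitely many subgroups of index $L$. So some power $(VU)^M$ of the map in Lemma \ref{annulus} has a lift which fixes every point over a corner, and every half-axis at such a point. Modify $VU$ by Lemma \ref{tune} with $\chi=1/M$ at all corners. The $M$-th power of the new map still has such a lift, and the lift satisfies the cone condition.

Near a point of local degree $l$, the lift is the time-one map of $I\sigma(l\theta)/l$. For $l=2$ this is a smooth saddle. For $l=1$, blow up and cap. For $l=L$, blow up. We obtain a disk map of saddle type. By (M1) and (M2), it is generated on a round disk by a Hamiltonian equal to $(I-I_0)\sigma(L\theta)/L$ near the boundary.

Compose the flow with one full rotation. The boundary expression becomes
\[
\const+(I-I_0)\Big(1-\frac{\sigma(\varphi)}L\Big)=\const+\frac{L(I-I_0)}{L+a_{1/L}(\varphi)},\qquad\varphi=L(t-\theta).
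\]
This is the type $(0/1,+,L,a_{1/L})$. Surround the disk by a block leading to $(0/1,+,L-1,\sigma)$, and then by blocks leading to $N=LQ$. The Hessian is bounded by compactness.
\end{proof}

\begin{prop}\label{disks}
There exist a $(+,\eps)$-disk and a $(-,\frac12+\eps)$-disk. The time-two map of the latter has exactly three fixed points. Over the time interval $[0,2]$, the linearized flow has rotation number $-1$ at the origin and $-\frac12$ at the other two.
\end{prop}
\begin{proof}
Suppose we have a $(+,\kappa)$-disk. Apply Lemma \ref{resonance} with $s=+$, using (b) for $-\frac12$ and (a) for each fraction in $(-\frac12,0)$. Nest these pieces with the fractions increasing outwards. Join consecutive pieces by Lemma \ref{join}(ii), and use that lemma once more to end at a circle of type $(0/1,-)$. Since $p/q\ge-\frac12$ and $q\ge2$, the result is a $(-,\kappa')$-disk with
\[
\kappa'=\tfrac12+\max\{\eps,\kappa/2\}.
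\]
Now do the same with $s=-$, starting from $\frac12$ and letting the fractions in $(0,\frac12)$ decrease outwards. Since $p\ge1$ and $q\ge2$, we get a $(+,\kappa'')$-disk with
\[
\kappa''=\max\{\eps,(\kappa'-1)/2\}\le\max\{\eps,\kappa/4\}.
\]
Start from Lemma \ref{start}. After finitely many rounds, and at least one, we have a $(+,\eps)$-disk. From it we obtain a $(-,\frac12+\eps)$-disk.

In both disks, \eqref{long} shows that a point of period at most $2$ is a branch point or lies in an island. The periods of such points are divisible by the corresponding $q$, so only the central piece matters. Thus the only fixed point of the $(+,\eps)$-disk is the origin. It is a stationary saddle in the rotating frame, so its rotation number is $\frac12$.

The time-two map of the other disk therefore fixes only the origin and the centers of the two central islands. In time $2$ the frame makes $-1$ turns. This gives the rotation numbers $-1$ and $-1+\frac12$.
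\end{proof}

\section{From Hamiltonians to contact and Finsler geometry}\label{secgeom}

\subsection{Two hypersurfaces in $\C^2$}

Let $k\in\{1,2\}$. In this section, constants $C$ do not depend on $\eps$.

Surround each disk of Proposition \ref{disks} by many further blocks with $p/q=0/1$ and with $N\ge LQ$ in a bounded range. Then rescale to the disk $\{I\le1\}$. We obtain a $(+,\eps)$-disk $H_+$ and a $(-,\frac12+\eps)$-disk $H_-$, in which the original disks have a radius $\varrho_0$ as small as we like. We arrange that the boundary parameters are $N=LQ$ for $H_+$ and $N+kL$ for $H_-$, and that both constants in \eqref{type} vanish.

On the added blocks, \eqref{slow} and $L/N\le\eps$ show that all first and second derivatives of $H_\pm$ in $(t,z)$ are $O(\eps)$. On the small central disks, all of them except $\nabla^2H_\pm$ tend to $0$ with $\varrho_0$. So we may assume that these are $O(\eps)$ too, and that $\varrho_0\le\eps$. In particular $|H_\pm|\le C\eps(1-I)$.

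Let $(\theta_1,I_1)$ and $(\theta_2,I_2)$ be the angle-action coordinates of $z=(z_1,z_2)\in\C^2$. Define
\begin{align*}
P_+(z)&=kH_+(k\theta_1,e^{-2\pi i\theta_1}z_2),&\Sigma^+&=\{I_2\le1,\ I_1+I_2+P_+=2\},\\
P_-(z)&=kH_-(k\theta_2,e^{-2\pi i\theta_2}z_1),&\Sigma^-&=\{I_1\le1,\ I_1+I_2+P_-=2\},
\end{align*}
and $\Sigma_k=\Sigma^+\cup\Sigma^-$. Let $\lambda_0=\frac12\langle iz,dz\rangle$ be the standard Liouville form.

\begin{prop}\label{hyper}
For small $\eps$, $\Sigma_k$ is a smooth star-shaped hypersurface, $O(\eps)$-close in $C^1$ to the sphere $\{\pi|z|^2=2\}$. All Reeb orbits of $\lambda_0|_{\Sigma_k}$ are hyperbolic. At points of $\Sigma^\pm$,
\begin{equation}\label{bounds}
|P_\pm|+|dP_\pm|\le C\eps,\qquad D^2P_\pm\ge-(k\pi+C\eps).
\end{equation}
Moreover, $\Sigma_2$ is invariant under $z\mapsto-z$.
\end{prop}
\begin{proof}
The set $\Sigma^+$ is a solid torus, the graph of $I_1$ as a function of $(\theta_1,z_2)$. Since $|P_+|\le C\eps(1-I_2)$, it lies in $\{I_2\le1\le I_1\}$, and similarly for $\Sigma^-$. The two halves meet exactly in their common boundary $\{I_1=I_2=1\}$.

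Put $\varphi=kL\theta_1-N(\theta_2-\theta_1)=kL\theta_2+(N+kL)(\theta_1-\theta_2)$. By \eqref{type}, near that torus both halves are given by the single equation
\[
(I_1+I_2-2)(N+\sigma(\varphi))+kL(I_2-1)=0.
\]
So $\Sigma_k$ is smooth.

Write $\zeta=e^{-2\pi i\theta_1}z_2$. The chain rule gives
\[
D^2P_+(v,v)=k\,\nabla^2H_+(d\zeta(v),d\zeta(v))+O(\eps)|v|^2,\qquad|d\zeta(v)|\le(1+C|\zeta|)|v|,
\]
and likewise for $P_-$. Outside the central disks $\nabla^2H_\pm=O(\eps)$. Inside them $|\zeta|\le\eps$ and $\nabla^2H_\pm\ge-\pi-2\pi\eps$. This proves \eqref{bounds}. In particular $\Sigma_k$ is transverse to the radial direction. Its radial projection to $S^3$ is then a covering, hence a diffeomorphism.

On $\Sigma^+$, with $t=k\theta_1$, we have
\[
d\lambda_0=d(I_1+I_2)\wedge d\theta_1+dI_2\wedge d(\theta_2-\theta_1)=\omega_\zeta-dH_+\wedge dt,
\]
where $\omega_\zeta$ is the area form in $\zeta$. So the Reeb trajectories are reparametrized trajectories of $H_+$. The same holds on $\Sigma^-$ with $H_-$. Each half is invariant, and therefore every Reeb orbit is hyperbolic.

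Finally, $z\mapsto-z$ fixes $\zeta$ and adds $k/2$ to $t$. It therefore preserves $\Sigma_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
By \eqref{bounds}, the local defining functions $\pi|z|^2+P_\pm$ of $\Sigma_1$ have Hessian at least $\pi-C\eps$. Their gradients have length $2\pi|z|+O(\eps)$. After rescaling $\Sigma_1$ by $\sqrt{\pi/2}$, its principal curvatures are at least $\frac12-C\eps$. A closed connected hypersurface with positive principal curvatures bounds a strictly convex body.
\end{proof}

\subsection{Conley--Zehnder indices on $\R P^3$}

Let $J(z_1,z_2)=(-\bar z_2,\bar z_1)$. This is an orthogonal complex structure anticommuting with $i$. The vectors $Jz$ and $iJz$ trivialize the standard contact structure on $S^3$ and on $\R P^3$.

\begin{proof}[Proof of Theorem \ref{main}]
The form $\lambda_0$ descends to $\Sigma_2/\pm1\cong\R P^3$, where it defines the standard tight contact structure. All its orbits are hyperbolic. The contractible ones are the projections of the orbits on $\Sigma_2$, with the same indices.

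We compare the global frame with the frame given by $\zeta$ on the solid torus $\Sigma^+$. It suffices to do so along the core $\{z_2=0\}$. There $d\zeta(Jz)=|z_1|e^{-4\pi i\theta_1}$ makes $-2$ turns. The same holds on $\Sigma^-$.

Let an orbit $\gamma$ wind $n\ge1$ times around $\Sigma^\pm$. It corresponds to a $2n$-periodic trajectory of $H_\pm$. Let $\operatorname{rot}$ be the rotation number of the linearized flow of $H_\pm$ along it over this time. The index of a hyperbolic orbit is twice its rotation number, so
\[
CZ(\gamma)=2(2n+\operatorname{rot}).
\]
A solution of $\dot v=i\nabla^2H\,v$ has angular velocity $\langle\nabla^2H\,v,v\rangle/|v|^2$. So on an $(s,\kappa)$-disk, $\operatorname{rot}\ge-2n\kappa$.

On $\Sigma^+$ this gives $CZ(\gamma)\ge4n(1-\eps)>3$. On $\Sigma^-$ it gives $CZ(\gamma)\ge2n(1-2\eps)$, which exceeds $3$ when $n\ge2$. The orbits on $\Sigma^-$ with $n=1$ are those listed in Proposition \ref{disks}, since the added blocks contribute none by \eqref{long}. Two of them have index $3$. The third is the core circle, which has index $2$.
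\end{proof}

\subsection{The Finsler metric}

We use the quaternionic description of the cotangent bundle of $S^2$; compare \cite{HP}. Let $b\colon\C^2\setminus0\to S^2$ be the projection to the space of $J$-complex lines. The form $\lambda_0$ vanishes on these lines. So
\[
\Xi(z)(db_z(v))=\tfrac12\langle iz,v\rangle
\]
defines a map $\Xi\colon\C^2\setminus0\to T^*S^2$ covering $b$, which pulls the tautological form back to $\lambda_0$.

The map $b$ is invariant under $\rho e^{\beta J}$ for $\rho>0$ and $\beta\in\R$. Since $iJ=-Ji$, we get
\[
\Xi(\rho e^{\beta J}z)(db_z(v))=\tfrac12\rho^2\langle e^{-2\beta J}iz,v\rangle.
\]
Thus on each line, $\Xi$ is complex squaring followed by a real linear isomorphism onto the cotangent fiber. In particular, $\Xi$ identifies $(\C^2\setminus0)/\pm1$ with the complement of the zero section.

\begin{proof}[Proof of Theorem \ref{finsler}]
It suffices to show that $\Xi(\Sigma_2)$ meets each cotangent fiber in a curve of positive curvature around the origin. It is then the unit cotangent bundle of a Finsler metric. The Legendre transformation identifies the tautological form on it with the Hilbert form.

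Fix a unit vector $z$. Parametrize the intersection of $\Sigma_2$ with the $J$-line through $z$ by $w(\beta)=\rho(\beta)e^{\beta J}z$. Differentiating $\pi\rho^2+P_\pm(w)=2$ and using \eqref{bounds} gives $\rho'=O(\eps)$. A second differentiation gives
\[
2\pi\rho\rho''+2\pi\rho'^2+D^2P_\pm(w',w')+dP_\pm(w'')=0.
\]
Here $|w'|^2=\rho^2+\rho'^2$ and $|w''|\le C+|\rho''|$. So \eqref{bounds} with $k=2$ yields $\rho''\le(1+C\eps)\rho$.

After squaring, the curve has polar radius $1/u$ at polar angle $2\beta$, where $u=\rho^{-2}$. Its curvature has the sign of
\[
u+\tfrac14u''=u\Big(1-\frac{\rho''}{2\rho}+\frac{3\rho'^2}{2\rho^2}\Big)\ge\big(\tfrac12-C\eps\big)u,
\]
which is positive for small $\eps$.
\end{proof}

\begin{thebibliography}{DDE}\small
\bibitem[AM]{AM} M. Abreu and L. Macarini, Dynamical convexity and elliptic periodic orbits for Reeb flows, \emph{Math. Ann.} 369 (2017).
\bibitem[Be]{Be} P. Berger, Coexistence of chaotic and elliptic behaviors among analytic, symplectic diffeomorphisms of any surface, arXiv:2105.08354.
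\bibitem[BT]{BT} P. Berger and D. Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} 349 (2019).
\bibitem[BL]{BL} C. Bonatti and R. Langevin, Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension, \emph{Ergodic Theory Dynam. Systems} 14 (1994).
\bibitem[BF]{BF} R. Bowen and J. Franks, The periodic points of maps of the disk and the interval, \emph{Topology} 15 (1976).
\bibitem[CGG]{CGG} E. \c Cineli, V. Ginzburg and B. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry, arXiv:2611.17542.
\bibitem[CO]{CO} G. Contreras and F. Oliveira, $C^2$ densely the 2-sphere has an elliptic closed geodesic, \emph{Ergodic Theory Dynam. Systems} 24 (2004).
\bibitem[CM]{CM} M. Costabel and A. McIntosh, On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, \emph{Math. Z.} 265 (2010).
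\bibitem[DDE]{DDE} G. Dell'Antonio, B. D'Onofrio and I. Ekeland, Periodic solutions of elliptic type for strongly nonlinear Hamiltonian systems, in \emph{The Floer Memorial Volume}, Birkh\"auser, 1995.
\bibitem[Do]{Do} V. Donnay, Geodesic flow on the two-sphere, Part I: Positive measure entropy, \emph{Ergodic Theory Dynam. Systems} 8 (1988).
\bibitem[Ek]{Ek} I. Ekeland, An index theory for periodic solutions of convex Hamiltonian systems, \emph{Proc. Sympos. Pure Math.} 45 (1986).
\bibitem[FS]{FS} B. Fayad and M. Saprykina, Realizing arbitrary $d$-dimensional dynamics by renormalization of $C^d$-perturbations of identity, arXiv:2103.15530.
\bibitem[Fe]{Fe} B. Ferreira, Elliptic Reeb orbit on some real projective three-spaces via ECH, arXiv:2305.06257.
\bibitem[FY]{FY} J. Franks and L.-S. Young, A $C^2$ Kupka--Smale diffeomorphism of the disk with no sources or sinks, \emph{Lecture Notes in Math.} 898, Springer, 1981.
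\bibitem[GST]{GST} J.-M. Gambaudo, S. van Strien and C. Tresser, H\'enon-like maps with strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither sinks nor sources, \emph{Nonlinearity} 2 (1989).
\bibitem[Gr]{Gr} A. I. Gryuntal', The existence of convex spherical metrics, all closed nonselfintersecting geodesics of which are hyperbolic, \emph{Math. USSR-Izv.} 14 (1980).
\bibitem[HP]{HP} A. Harris and G. Paternain, Dynamically convex Finsler metrics and $J$-holomorphic embedding of asymptotic cylinders, \emph{Ann. Global Anal. Geom.} 34 (2008).
\bibitem[Ho]{Ho} L. H\"ormander, The boundary problems of physical geodesy, \emph{Arch. Rational Mech. Anal.} 62 (1976).
\bibitem[HS]{HS} U. Hryniewicz and P. Salom\~ao, Elliptic bindings for dynamically convex Reeb flows on the real projective three-space, arXiv:1505.02713.
\bibitem[Ka]{Ka} A. Katok, Bernoulli diffeomorphisms on surfaces, \emph{Ann. of Math.} 110 (1979).
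\bibitem[Lo]{Lo} Y. Long, Multiplicity and stability of closed geodesics on Finsler 2-spheres, \emph{J. Eur. Math. Soc.} 8 (2006).
\bibitem[LZ]{LZ} Y. Long and C. Zhu, Closed characteristics on compact convex hypersurfaces in $\R^{2n}$, \emph{Ann. of Math.} 155 (2002).
\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{Introduction to Symplectic Topology}, 3rd ed., Oxford University Press, 2017.
\bibitem[Pr]{Pr} F. Przytycki, Examples of conservative diffeomorphisms of the two-dimensional torus with coexistence of elliptic and stochastic behaviour, \emph{Ergodic Theory Dynam. Systems} 2 (1982).
\bibitem[Sh]{Sh} T. Shibata, Elliptic bindings and the first ECH spectrum for convex Reeb flows on lens spaces, arXiv:2309.09133.
\bibitem[St]{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\end{thebibliography}
\end{document}
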